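\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\nm}[1]{[\![#1]\!]}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{Type II blowup with prescribed rate for supercritical wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that corotational wave maps from $(1+d)$-dimensional Minkowski space into the $d$-sphere can blow up from smooth data without being self-similar, in every dimension $d\geq3$. The gradient at the origin can be prescribed exactly and may grow arbitrarily fast. For $3\leq d\leq6$ we prove that a logarithmico-exponential type II rate occurs if and only if it is faster than every power. The construction also gives type II blowup for supercritical Yang--Mills and focusing wave equations below the Joseph--Lundgren threshold.
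\end{abstract}
\maketitle

\section{Introduction}

\noindent A \emph{wave map} from $\R^{1+d}$ into $\mathbb S^d\subset\R^{d+1}$ is a solution of
\begin{equation}\label{wm}
\partial_t^2U-\Delta U=(|\nabla U|^2-|\partial_tU|^2)U .
\end{equation}
For $d\geq3$ the equation is energy-supercritical. It preserves the class of \emph{corotational} maps
\[
U(t,x)=\begin{pmatrix}\sin(\psi(t,|x|))\frac{x}{|x|}\\ \cos(\psi(t,|x|))\end{pmatrix},
\]
where $\psi(t,r)$ is smooth and odd in $r$, and on this class it reads
\begin{equation}\label{cor}
\partial_t^2\psi-\partial_r^2\psi-\frac{d-1}{r}\partial_r\psi+\frac{d-1}{2r^2}\sin(2\psi)=0 .
\end{equation}
If $\partial_r\psi(t,0)>0$, we call $\lambda(t):=1/\partial_r\psi(t,0)$ the \emph{scale} of the solution. The basic example of blowup is the self-similar solution
\[
\psi_*(t,r)=2\arctan\frac{r}{\sqrt{d-2}\,(T-t)}
\]
from \cite{Sha,TS,BB}, whose scale is proportional to $T-t$. Donninger and Wallauch \cite{DW} proved that for $d=4$ it is stable in the critical Sobolev space, and Donninger and Moscatelli \cite{DM} proved stability at high regularity without symmetry for all $d\geq3$.

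These results describe the evolution near $\psi_*$. They leave open the global question that motivates them: is every singularity self-similar? A blowup with $\lambda(t)=o(T-t)$ is said to be of \emph{type II}. For $d\geq7$ such solutions exist \cite{GIN}, and their construction depends on the stability of the equator map $\psi=\frac\pi2$. For $3\leq d\leq6$ the equator map has infinitely many unstable directions. To our knowledge, all corotational singularities that have been constructed or observed numerically in these dimensions are self-similar, and the parabolic analogy \cite{MM} suggests that there are no others. We show that there are.

Let $Q$ be the static solution of Eq.~\eqref{cor} with $Q(0)=0$ and $Q'(0)=1$. We call $\lambda:[0,T]\to[0,\infty)$ \emph{admissible} if $\lambda^{1/N}\in C^\infty([0,T])$ for every $N\in\mathbb N$. Examples are
\[
e^{-\log^2(T-t)},\qquad e^{-1/(T-t)},\qquad \exp\big(-e^{1/(T-t)}\big).
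\]

\begin{thm}\label{main}
Let $d\geq3$ and $T>0$. Let $\lambda$ be admissible, positive on $[0,T)$, and $\lambda(T)=0$. Then there are smooth corotational initial data, constant outside a compact set, whose evolution $U$ is smooth on $([0,T]\times\R^d)\setminus\{(T,0)\}$ and satisfies
\[
\partial_r\psi(t,0)=\frac1{\lambda(t)},\qquad \|\nabla U(t,\cdot)\|_{L^\infty(\R^d)}\simeq\frac1{\lambda(t)}
\]
for all $t\in[0,T)$. For every $m\in\mathbb N$ we have
\[
\Big|\psi(t,r)-Q\Big(\frac r{\lambda(t)}\Big)\Big|\leq C_m\big(\lambda(t)^{\frac14}+r^m\big),\qquad 0\leq t<T,\quad 0\leq r\leq1,
\]
and $\psi(T,r)-\frac\pi2$ vanishes to infinite order as $r\to0$.
\end{thm}

An admissible function vanishes to infinite order at its zeros, so these rates are faster than every power. Our second result shows that this is forced when $d\leq6$. Set
\begin{equation}\label{gamma}
\gamma:=-\frac{d-2}2+\frac12\sqrt{d^2-8d+8}.
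\end{equation}
For $d\geq3$, this number is real if and only if $d\geq7$.

\begin{thm}\label{rigid}
Let $d\geq3$ and let $\psi$ be a solution of Eq.~\eqref{cor} that is smooth on the closed truncated cone $\{0\leq t<T,\ r\leq T-t\}$. Suppose its scale satisfies
\begin{equation}\label{regvar}
\frac{\lambda(t)}{T-t}\to0,\qquad -\frac{(T-t)\lambda'(t)}{\lambda(t)}\to\beta<\infty,\qquad |\lambda^{(k)}(t)|\leq \frac{C_k\lambda(t)}{(T-t)^{k}}
\end{equation}
as $t\to T$, for all $k\in\mathbb N$. Then $\beta\gamma$ is a negative integer. In particular, no such solution exists for $3\leq d\leq6$.
\end{thm}

Recall that a function is \emph{logarithmico-exponential} if it is built from the variable and real constants by finitely many algebraic operations, exponentials, and logarithms \cite{Har}. In this class the two theorems give a complete answer.

\begin{cor}\label{iff}
Let $3\leq d\leq6$ and let $\lambda$ be a positive logarithmico-exponential function of $T-t$ with $\lambda(t)=o(T-t)$. Then $\lambda$ is the scale of a smooth corotational wave map on $[t_0,T)\times\R^d$ for some $t_0<T$ if and only if $\lambda(t)=O((T-t)^k)$ for every $k$.
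\end{cor}

\subsection{Discussion}

\subsubsection{Blowup rates are unbounded}
If $\theta\geq0$ is smooth, then $e^{-1/\theta}$ is admissible and bounded by $\theta$. Every positive continuous function on $[0,T)$ dominates some $\theta\in C^\infty([0,T])$ that vanishes exactly at $T$. Hence there is no universal upper bound on the growth of the gradient, in any dimension $d\geq3$.

\subsubsection{The role of the dimension}
For $\lambda\ll r\ll T-t$ one has $Q(r/\lambda)\approx\frac\pi2+\Re(q\,r^\gamma\lambda(t)^{-\gamma})$ with a constant $q\neq0$. Heuristically, the singularity comes from smooth data if $\lambda^{-\gamma}$ is smooth at $t=T$. For real $\gamma$ this allows $\lambda\simeq(T-t)^{k/|\gamma|}$ with $k\in\mathbb N$. These are the rates found in \cite{GIN}, and Theorem \ref{rigid} shows that under \eqref{regvar} there are no other exponents. For nonreal $\gamma$, the function $\lambda^{-\gamma}$ spirals into the origin, and it can only do so smoothly if it is flat.

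\subsubsection{The singular set}
The method does not stop at the first singularity.

\begin{thm}\label{set}
Let $d\geq3$ and let $Z\subset(0,T]$ be any compact set. There is a weak solution $U$ of Eq.~\eqref{wm} on $[0,T]\times\R^d$, with smooth initial data and finite, conserved energy, whose singular set is exactly $Z\times\{0\}$. At every time, $U$ is the limit in the energy norm of smooth wave maps on $[0,T]\times\R^d$ whose data converge in $C^\infty$.
\end{thm}

For instance, $Z$ may be a Cantor set of positive measure.

\subsubsection{Other equations}
Consider the focusing wave equation
\begin{equation}\label{nlw}
\partial_t^2u-\Delta u=u^p\quad\text{on }\R^{1+d},\qquad d\geq3,\quad p\in\mathbb N,\quad p>\tfrac{d+2}{d-2},
\end{equation}
and the equivariant Yang--Mills equation
\begin{equation}\label{ym}
\partial_t^2u-\partial_r^2u-\frac{d+1}r\partial_ru=(d-2)u^2(3-r^2u),\qquad d\geq5 .
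\end{equation}
Let $\alpha=\frac2{p-1}$ in the first case and $\alpha=2$ in the second. The self-similar rate is then $(T-t)^{-\alpha}$.

\begin{thm}\label{other}
Let $\lambda$ be as in Theorem \ref{main}. For each of these equations there are $t_0<T$ and smooth, radial, compactly supported data at time $t_0$ whose evolution is smooth for $t_0\leq t<T$ and satisfies $u(t,0)=\lambda(t)^{-\alpha}$.
\end{thm}

This covers $\partial_t^2u-\Delta u=u^7$ on $\R^{1+3}$. In that range the corresponding heat equation has no radial type II blowup, under mild assumptions \cite{MM}.

\subsubsection{What remains open}
The proof of Theorem \ref{set} shows that our singularities can be removed by arbitrarily small smooth perturbations of the data. They are therefore consistent with the conjecture \cite{BCT} that \emph{generic} blowup is governed by $\psi_*$, which we do not address. Theorem \ref{rigid} also does not classify all singularities, since it assumes that the scale varies regularly.

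\subsection{Related results}
Self-similar solutions of Eq.~\eqref{cor} are constructed in \cite{Sha,TS,Biz,BB}, and their role in the dynamics is studied numerically in \cite{BCT,BBM}. For the stability of $\psi_*$ see \cite{Don,CDG,DW,Glo} in the corotational class and \cite{WKD,DM} in general.

The closest earlier result is due to Ghoul, Ibrahim, and Nguyen \cite{GIN}, who construct smooth type II solutions of Eq.~\eqref{cor} for $d\geq7$ with a discrete set of polynomial rates. It follows work of Herrero and Vel\'azquez \cite{HV} on the heat equation, Merle, Rapha\"el, and Rodnianski \cite{MRR} on the Schr\"odinger equation, and Collot \cite{Col} on Eq.~\eqref{nlw}. All of these lie above the Joseph--Lundgren threshold, that is, the exponent corresponding to $\gamma$ is real. For harmonic maps this threshold goes back to J\"ager and Kaul \cite{JK}.

In the critical dimension $d=2$, type II blowup is the rule \cite{KST,RR}. Adding dummy variables to such solutions gives type II singularities in higher dimensions as well, but these are neither corotational nor isolated. Continua of blowup rates, from data of finite regularity, were found by Krieger, Schlag, and Tataru \cite{KST}; see also \cite{DHKS,JLR} and, for a supercritical problem, \cite{BMP}.

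Our proof borrows three ideas. Improving a rescaled static solution by solving a sequence of ODEs is the first step of \cite{KST}. Exchanging space and time in a one-dimensional wave equation is a classical device in control theory, see e.g.~\cite{Zua}. Scale functions that are flat on a given closed set were used by Simon \cite{Sim} to build minimal hypersurfaces with prescribed singular set, for a perturbed ambient metric.

\subsection{Outline of the proof}

\subsubsection{Evolution from the axis}
We prescribe $\partial_r\psi(t,0)$ for all $t$ and solve Eq.~\eqref{cor} in the direction of increasing $r$. In this direction the equator map attracts the static solution for every $d\geq3$, and its instability in time plays no role. The initial data are read off at the end. The point to be proved is that they are smooth across the backward lightcone of the singularity.

\subsubsection{Control near the axis}
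If $\lambda$ varies on a time scale $\ell$, we show that the solution stays close to $Q(r/\lambda)$ for $r\leq\ell$, uniformly in the size of $\lambda/\ell$. For admissible $\lambda$ we may take $\ell\simeq\lambda^{1/N}$ with $N$ arbitrary. On the curve $r=\ell(t)$ the solution then differs from $\frac\pi2$ by an arbitrarily high power of $r$.

\subsubsection{Control away from the axis}
The radial evolution loses only a fixed power of $r$. Hence the high order of vanishing propagates from this curve to the whole region beyond it, together with any given number of time derivatives.

\subsubsection{Rigidity}
Under \eqref{regvar}, suitable rescalings of $\psi-\frac\pi2$ converge to an explicit hypergeometric solution of the linearized equation. The limit inherits smoothness at the lightcone, which forces the hypergeometric series to terminate.

\section{Evolution in the radial direction}

In Sections 2--4 we study the equation
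\begin{equation}\label{gen}
\W\psi:=r^2(\partial_r^2-\partial_t^2)\psi+br\partial_r\psi=f(\psi),
\end{equation}
which is invariant under $(t,r)\mapsto(\ell t,\ell r)$. We assume that $b>1$ and that $f\in C^\infty(\R)$ has the following properties.
\begin{itemize}
\item[(A1)] All derivatives of $f$ of positive order are bounded.
\item[(A2)] There are $\alpha>0$ and a smooth function $g$ on $[0,\infty)\times\R$ such that
\[ f(r^\alpha u)=r^\alpha\big[\alpha(\alpha+b-1)u+r^2g(r^2,u)\big]. \]
\item[(A3)] The primitive $F(\psi)=\int_0^\psi f$ is positive on an interval $(0,\psi_{\max})$ and vanishes at $\psi_{\max}$. In this interval $f$ has exactly one zero $\psi_\infty$, and $f'(\psi_\infty)<0$.
\end{itemize}
Eq.~\eqref{cor} is the case $b=d-1$, $f(\psi)=\frac{d-1}2\sin(2\psi)$, with $\alpha=1$, $\psi_{\max}=\pi$, and $\psi_\infty=\frac\pi2$.

We call $\psi$ \emph{regular} if $\psi=r^\alpha u$, where $u$ is smooth up to $r=0$ and even in $r$. It has \emph{scale} $\lambda$ if $u(t,0)=\lambda(t)^{-\alpha}$. For regular $\psi$,
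\begin{equation}\label{ueq}
\W\psi-f(\psi)=r^{\alpha+2}\Big[\partial_r^2u+\frac{b+2\alpha}r\partial_ru-\partial_t^2u-g(r^2,u)\Big].
\end{equation}

Away from the axis, Eq.~\eqref{gen} is a one-dimensional wave equation with a globally Lipschitz nonlinearity, and either $t$ or $r$ may serve as the evolution variable. Picard iteration in d'Alembert's formula thus gives the following classical fact, cf.~\cite[Section 2]{DW}.

\begin{lem}\label{wp}
Let $\Delta\subset\{r>0\}$ be a compact triangle with two characteristic sides and base parallel to one of the coordinate axes. Smooth Cauchy data on the base determine a unique smooth solution of Eq.~\eqref{gen} on $\Delta$, which depends continuously on the data in $C^\infty$.
\end{lem}

We measure functions by the scale-invariant pointwise quantity
\[
\nm v:=\max\big\{|v|,\ |r(\partial_r+\partial_t)v|,\ |r(\partial_r-\partial_t)v|\big\}.
\]
A region $\D\subset\{r>0\}$ is \emph{determined by} a set $\Gamma$ if from each of its points the three rays with $dt/dr\in\{0,\pm1\}$, followed towards decreasing $r$, stay in $\D$ until they reach $\Gamma$. We allow $\Gamma$ to lie on the axis. Set
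\[ K:=1+b+\|f'\|_{L^\infty}. \]

\begin{lem}\label{side}
Let $\D$ be determined by $\Gamma$, and let $h=h(r)>0$ be such that $r^{-K-1}h$ is nondecreasing. Suppose that $v\in C^2$ satisfies $\sup_\D\nm v/h<\infty$ and
\[
|\W v|\leq\|f'\|_{L^\infty}|v|+Ah\quad\text{in }\D,\qquad \nm v\leq Ah\quad\text{on }\Gamma\cap\{r>0\}.
\]
Then $\nm v\leq(K+2)Ah$ in $\D$.
\end{lem}

\begin{proof}
With $X_\pm=r(\partial_r\pm\partial_t)v$ we have
\[
r\partial_rv=\tfrac12(X_++X_-),\qquad r(\partial_r\mp\partial_t)X_\pm=X_\pm-\tfrac b2(X_++X_-)+\W v .
\]
The right-hand sides are bounded by $K\nm v+Ah$. Let $M=\sup_\D\nm v/h$. We integrate each equation along its ray, starting from $\Gamma$. If the ray starts on the axis, the initial value is zero because $M<\infty$. Since $\int_0^rh(r')\frac{dr'}{r'}\leq\frac{h(r)}{K+1}$, we obtain $M\leq A+\frac{KM+A}{K+1}$, which is the claim.
\end{proof}

The difference $v$ of two solutions of Eq.~\eqref{gen} satisfies $|\W v|\leq\|f'\|_{L^\infty}|v|$. Hence two solutions on a triangle
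\[ \Delta(t_0,\ell):=\{(t,r):r\geq0,\ |t-t_0|+r\leq\ell\} \]
coincide as soon as $\nm v=O(r^{K+1})$.

\section{ODE analysis}

\subsection{The static solution}
By the usual Volterra iteration, an equation $u''+\frac nru'=G(r^2,u)$ with $n>0$ and smooth $G$ has a unique smooth even solution near $r=0$ with given $u(0)$, and it depends smoothly on parameters. By Eq.~\eqref{ueq} and (A1), there is thus a regular static solution $Q$ of Eq.~\eqref{gen} with scale $1$, defined on $[0,\infty)$. We write $y$ for its argument. In the variable $s=\log y$,
\begin{equation}\label{pend}
Q_{ss}+(b-1)Q_s=f(Q).
\end{equation}
The energy $\frac12Q_s^2-F(Q)$ has derivative $-(b-1)Q_s^2$ and vanishes at $s=-\infty$, so it is negative. By (A3), $Q$ remains in $(0,\psi_{\max})$, and LaSalle's principle gives $(Q,Q_s)\to(\psi_\infty,0)$ as $s\to\infty$. This equilibrium is a sink, so the convergence is exponential.

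Fix $\sigma\in(0,2]$ such that all solutions of $v_{ss}+(b-1)v_s=f'(\psi_\infty)v$ are $O(e^{-\sigma s})$ as $s\to\infty$, and set
\[ \varpi(y):=y^\alpha(1+y)^{-\alpha-\sigma}. \]
For Eq.~\eqref{cor} the characteristic equation is $\gamma^2+(d-2)\gamma+d-1=0$. Its roots are distinct and one of them is \eqref{gamma}. In this case we write $\gamma=-\sigma+i\omega$, which defines an allowed value $\sigma\in[\frac12,2]$.

\begin{lem}\label{green}
For $k\geq1$ and $y>0$ we have
\begin{equation}\label{Qb}
|(y\partial_y)^kQ(y)|\lesssim_k\varpi(y),\qquad |Q(y)-\psi_\infty|\lesssim y^{-\sigma}.
\end{equation}
If $y^2v''+byv'-f'(Q)v=e$ and $|v|+|yv'|=o(y^\alpha)$ as $y\to0$, then
\begin{equation}\label{Gb}
|v(y)|+|yv'(y)|\lesssim\varpi(y)\int_0^y\frac{|e(y')|}{\varpi(y')}\frac{dy'}{y'} .
\end{equation}
\end{lem}

\begin{proof}
The coefficient $f'(Q)$ converges exponentially as $s\to\pm\infty$. At $-\infty$ the limiting equation has the exponents $\alpha$ and $1-b-\alpha<\alpha$. Gronwall's inequality on each half-line shows that the propagator of the homogeneous equation for $(v,v_s)$, from $y'$ to $y\geq y'$, is $O(\varpi(y)/\varpi(y'))$. Variation of constants gives \eqref{Gb}. The function $Q_s$ solves the homogeneous equation and is $O(y^\alpha)$ at $0$ together with $Q_{ss}$. This gives \eqref{Qb} for $k=1,2$. The other bounds follow by differentiating Eq.~\eqref{pend} and by integrating $Q_s$.
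\end{proof}

The next lemma is only needed for Theorem \ref{rigid}.

\begin{lem}\label{tail}
For Eq.~\eqref{cor} there is a $q\neq0$, real if $d\geq7$, such that
\[ Q(y)=\tfrac\pi2+\Re(qy^\gamma)+o(y^{-\sigma})\qquad(y\to\infty). \]
\end{lem}

\begin{proof}
Let $\gamma_-$ be the second root, $x=\frac\pi2-Q$, and $z=x_s-\gamma_-x$. Then
\[ z_s-\gamma z=(d-1)\big(x-\tfrac12\sin(2x)\big)=O(|x|^3), \]
so $e^{-\gamma s}z$ has a limit $z_\infty$ by \eqref{Qb}. It suffices to show $z_\infty\neq0$, because $x$ is recovered from $x=\Im z/\omega$ if $d\leq6$ and by integrating $x_s-\gamma_-x=z$ if $d\geq7$.

If $d\leq6$, then $|z|\simeq|x|+|x_s|>0$. The logarithmic derivative of $e^{-\gamma s}z$ is therefore $O(e^{-2\sigma s})$, and $z_\infty\neq0$. If $d\geq7$, then $x$ and $z$ are positive near $s=-\infty$, and $e^{-\gamma s}z$ increases as long as $x>0$. At a first zero of $x$ we would have $x_s=z>0$, which is impossible. Thus $z_\infty>0$.
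\end{proof}

\subsection{Approximate solutions}

\begin{lem}\label{app}
Let $\lambda$ be smooth and positive on $[-1,1]$ with $|\lambda^{(k)}|\leq\Lambda_k\lambda$ for all $k\geq1$. There are regular functions $\psi_0=Q(r/\lambda),\psi_1,\psi_2,\dots$ on $[-1,1]\times[0,1]$, all with scale $\lambda$, such that $E_j:=\W\psi_j-f(\psi_j)$ satisfies
\[
|\partial_t^kE_j|+\nm{\partial_t^k(\psi_{j+1}-\psi_j)}\lesssim r^{2j+2}\varpi(r/\lambda)
\]
for all $j,k\geq0$. The constants depend on $\lambda$ only through the $\Lambda_i$.
\end{lem}

\begin{proof}
All derivatives of $\log\lambda$ are bounded, so $|\partial_t^k\psi_0|\lesssim\varpi(r/\lambda)$ for $k\geq1$ by \eqref{Qb}. This gives the bound on $E_0=-r^2\partial_t^2\psi_0$.

Suppose that $\psi_0,\dots,\psi_j$ have been found and that the bound on $E_j$ holds. By Eq.~\eqref{ueq}, $E_j=r^{\alpha+2}e_j$ with $e_j$ smooth and even. Write $\psi_0=r^\alpha u_0$, and let $u$ be the smooth even solution of the linear ODE
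\[
\partial_r^2u+\frac{b+2\alpha}r\partial_ru-\partial_2g(r^2,u_0)u=-e_j,\qquad u(t,0)=0 .
\]
Then $v=r^\alpha u$ is regular, its $t$-derivatives are $O(r^{\alpha+2})$, and
\[
r^2\partial_r^2v+br\partial_rv-f'(\psi_0)v=-E_j .
\]
Differentiating $k$ times in $t$ gives the same equation for $\partial_t^kv$, with a source bounded by $C(|\partial_t^kE_j|+\sum_{i<k}|\partial_t^iv|)$. By \eqref{Gb} with $y=r/\lambda(t)$ and induction on $k$,
\[ |\partial_t^kv|+|r\partial_r\partial_t^kv|\lesssim r^{2j+2}\varpi(r/\lambda). \]
We set $\psi_{j+1}=\psi_j+v$ and compute
\[
E_{j+1}=-r^2\partial_t^2v-v\int_0^1\big[f'(\psi_j+\theta v)-f'(\psi_0)\big]d\theta .
\]
The function $\psi_j+\theta v-\psi_0$ and all its $t$-derivatives are $O(r^2)$, and so the same holds for the integral. This gives the bound on $E_{j+1}$.
\end{proof}

\section{Solutions with prescribed scale}

\subsection{Control near the axis}

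\begin{prop}\label{inner}
Let $\lambda$ be smooth and positive on $[t_0-\ell,t_0+\ell]$, with $|\lambda^{(k)}|\leq\Lambda_k\ell^{-k}\lambda$ for all $k\geq1$. Then Eq.~\eqref{gen} has a unique regular solution $\psi$ with scale $\lambda$ on $\Delta(t_0,\ell)$. For every $k\geq0$,
\begin{equation}\label{inb}
\nm{\partial_t^k\big(\psi-Q(r/\lambda)\big)}\leq C_k\,\ell^{-k}\Big(\frac r\ell\Big)^2\varpi\Big(\frac r\lambda\Big),
\end{equation}
where $C_k$ depends on $\lambda$, $\ell$, and $t_0$ only through the $\Lambda_i$.
\end{prop}

\begin{proof}
By scaling we may take $t_0=0$ and $\ell=1$. Write $\Delta=\Delta(0,1)$.

By Eq.~\eqref{ueq}, all Taylor coefficients of a regular solution at $r=0$ are determined by its scale. Two such solutions therefore agree to infinite order on the axis, and they coincide by Lemma \ref{side}.

For existence, choose $J$ with $2J+2-\sigma\geq K+1$ and set
\[ h(r)=r^{2J+2}\varpi(r/\lambda(0)). \]
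Then $r^{-K-1}h$ is nondecreasing, $h\leq1$ on $(0,1]$, and $|\partial_t^kE_J|\lesssim h$ because $\lambda(t)\simeq\lambda(0)$. By Lemma \ref{wp}, there is a solution $\psi_J+v_n$ on $\Delta\cap\{r\geq\frac1n\}$ such that $v_n$ has zero Cauchy data on $r=\frac1n$. It satisfies
\begin{equation}\label{rem}
\W v_n=f(\psi_J+v_n)-f(\psi_J)-E_J .
\end{equation}
We claim that $\nm{\partial_t^kv_n}\lesssim h$, uniformly in $n$ and with constants as in the statement. Suppose this holds for all orders below $k$. Differentiating Eq.~\eqref{rem} $k$ times, the only term on the right that contains $\partial_t^kv_n$ is $f'(\psi_J+v_n)\partial_t^kv_n$. Apart from $\partial_t^kE_J$, each remaining term is bounded by a multiple of some $|\partial_t^iv_n|$ with $i<k$. Hence
\[ |\W\partial_t^kv_n|\leq\|f'\|_{L^\infty}|\partial_t^kv_n|+Ch, \]
and Lemma \ref{side} proves the claim. The case $k=0$ follows in the same way directly from Eq.~\eqref{rem}.

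In the rest of the proof, constants may depend on $\lambda$. The function $E_J$ is regular and $O(r^{\alpha+2J+2})$, so the same bound holds for $(r\partial_r)^i\partial_t^kE_J$. Solving Eq.~\eqref{rem} for $(r\partial_r)^2v_n$, we find by induction on $i$ that
\[ (r\partial_r)^i\partial_t^kv_n=O(r^{\alpha+2J+2}) \]
uniformly in $n$. A subsequence converges to a function $v$ with the same bounds, and $\psi=\psi_J+v$ solves Eq.~\eqref{gen} for $r>0$. By Lemma \ref{side}, $\psi$ does not depend on $J$. As $J$ is arbitrarily large, $\psi$ is regular with scale $\lambda$. Finally, \eqref{inb} follows from the claim and Lemma \ref{app}.
\end{proof}

By uniqueness, every smooth positive function on $\R$ is the scale of a unique regular solution on $\R\times[0,\infty)$.

\subsection{Control away from the axis}
We now allow the scale to vanish.

\begin{prop}\label{outer}
Let $\lambda:\R\to[0,\infty)$ be locally constant outside a compact set, with $\lambda^{1/N}\in C^\infty(\R)$ for all $N$. Let $Z=\lambda^{-1}(0)$. Then there are regular solutions $\psi^n$ of Eq.~\eqref{gen} on $\R\times[0,\infty)$, with positive scales $\lambda_n\geq\lambda$, that converge in $C^\infty_{\mathrm{loc}}(\R\times(0,\infty))$ to a solution $\psi$. Near each point $(t,0)$ with $t\notin Z$, we have $\psi=\psi^n$ for large $n$, and $\psi$ has scale $\lambda$. Moreover, for all $m,R>0$ and $0<r\leq R$,
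\begin{align}
|\psi-Q(r/\lambda)|&\lesssim_{m,R}\lambda^{\sigma/2}+r^m&&\text{if }t\notin Z,\label{o1}\\
\nm{\psi-\psi_\infty}&\lesssim_{m,R}r^m&&\text{if }t\in Z,\label{o2}\\
\nm{\psi^n}&\lesssim_R\Big(\frac r{r+\lambda_n}\Big)^\alpha&&\text{for all }t\text{ and }n.\label{o3}
\end{align}
\end{prop}

\begin{proof}
\emph{Step 1: Regularization.} Choose a smooth $\chi$ with $0\leq\chi\leq1$, $\chi=1$ on $[0,1]$, and $\chi=0$ on $[2,\infty)$. Set $\lambda_n=\lambda+\frac1n\chi(n\lambda)$, and let $\psi^n$ be the regular solution with scale $\lambda_n$. We have
\begin{equation}\label{lamn}
|\lambda_n^{(j)}|\leq C_{j,N}\lambda_n^{1-j/N}\qquad\text{for all }j,N\geq1,
\end{equation}
uniformly in $n$. Indeed, Leibniz' rule for $\lambda=(\lambda^{1/N})^N$ gives $|\lambda^{(j)}|\lesssim\lambda^{1-j/N}$ for $j\leq N$, and $\lambda^{(j)}$ is bounded for $j>N$. The derivatives of $\frac1n\chi(n\lambda)$ are supported where $\lambda\simeq\lambda_n\simeq\frac1n$, and the chain rule gives the same bound for them. All constants below are independent of $n$.

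\emph{Step 2: The inner region.} Fix $k\in\mathbb N$ and $m\geq K+1$, and choose $N\geq2$ with
\[ \sigma(N-1)-k\geq m . \]
Set $\ell(t)=c\lambda_n(t)^{1/N}$. By \eqref{lamn} we can fix $c>0$ so small that $|\ell'|\leq\frac12$. Then $\ell(t)\simeq\ell(t_0)$ for $|t-t_0|\leq\ell(t_0)$, and \eqref{lamn} shows that Proposition \ref{inner} applies on $\Delta(t_0,\ell(t_0))$, uniformly in $t_0$. Consequently,
\begin{equation}\label{in2}
\nm{\partial_t^j\big(\psi^n-Q(r/\lambda_n)\big)}\lesssim\ell^{-j}(r/\ell)^2\varpi(r/\lambda_n)\qquad\text{for }r\leq\ell(t).
\end{equation}
On the curve $\Gamma=\{r=\ell(t)\}$, \eqref{in2} and \eqref{Qb} give
\[
\nm{\partial_t^j(\psi^n-\psi_\infty)}\lesssim\ell^{-j}(\lambda_n/\ell)^\sigma\simeq\ell^{\sigma(N-1)-j}\lesssim r^m,\qquad 0\leq j\leq k.
\]

\emph{Step 3: The outer region.} The region $\D=\{\ell(t)\leq r\leq R\}$ is determined by $\Gamma$. We claim that
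\begin{equation}\label{out2}
\nm{\partial_t^j(\psi^n-\psi_\infty)}\lesssim r^m\qquad\text{in }\D,\quad 0\leq j\leq k .
\end{equation}
For fixed $n$, the quotient of the two sides is bounded, because $\D$ has positive distance from the axis and $\psi^n$ is static there for large $|t|$. The constant $\psi_\infty$ solves Eq.~\eqref{gen}, so the case $j=0$ follows from Lemma \ref{side} with $h=r^m$. For $j\geq1$ we have
\[ \W\partial_t^j\psi^n=f'(\psi^n)\partial_t^j\psi^n+G_j, \]
where $G_j$ is a sum of products of derivatives $\partial_t^i\psi^n$, $1\leq i<j$, with bounded coefficients. Inductively $|G_j|\lesssim r^m$, and Lemma \ref{side} applies again.

\emph{Step 4: The limit.} Since $k$ is arbitrary, \eqref{in2}, \eqref{out2}, and the equation bound all derivatives of $\psi^n$ on compact subsets of $\{r>0\}$. We pass to a convergent subsequence and call the limit $\psi$. If $\lambda(t)>0$, then $\lambda_n=\lambda$ on a fixed neighborhood of $t$ for large $n$. By uniqueness, $\psi^n$ is then independent of $n$ near $(t,0)$.

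For $r\leq\ell$ we have $(r/\ell)^2\varpi(r/\lambda_n)\leq(\lambda_n/\ell)^\sigma\lesssim\lambda_n^{\sigma/2}$, since $\sigma\leq2$ and $N\geq2$. For $r\geq\ell$ we have $|Q(r/\lambda_n)-\psi_\infty|\lesssim\lambda_n^{\sigma/2}$. Thus \eqref{in2} and \eqref{out2} imply \eqref{o1}. If $t\in Z$, then $\ell(t)\to0$ as $n\to\infty$, and \eqref{o2} follows from \eqref{out2}. Finally, \eqref{o3} follows from \eqref{in2} and \eqref{Qb} for $r\leq\ell$. For $r\geq\ell$ it follows from \eqref{out2}, because there $r\gtrsim\lambda_n$.
\end{proof}

\section{Rigidity of the blowup rate}

In this section $\psi$ is as in Theorem \ref{rigid}, with time shifted so that the blowup occurs at $t=0$. The first two conditions in \eqref{regvar} imply $\beta\geq1$. We set
\[
\phi=\psi-\tfrac\pi2,\qquad \mu(s)=\Big(\frac{\lambda(-s)}s\Big)^\sigma .
\]
Then $\mu(s)\to0$ and $s\mu'(s)/\mu(s)\to(\beta-1)\sigma$ as $s\to0$.

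Let $\rho<1$. For small $|t|$, Proposition \ref{inner} applies on $\Delta(t,\rho|t|)$, uniformly in $t$. Together with \eqref{Qb} it gives, for $r\leq\rho|t|$ and all $k$,
\begin{equation}\label{r1}
\begin{split}
\nm{\partial_t^k(\psi-Q(r/\lambda))}&\lesssim_{k,\rho}|t|^{-k}(r/|t|)^{2-\sigma}\mu(|t|),\\
\nm{\partial_t^k\phi}&\lesssim_{k,\rho}|t|^{-k}(r/|t|)^{-\sigma}\mu(|t|).
\end{split}
\end{equation}

\subsection{The limit inside the lightcone}
In the open cone $\mathcal C=\{0<r<-t\}$ define
\[
Y(t,r)=r^\gamma|t|^{-\beta\gamma}\,{}_2F_1\Big(\frac{\beta\gamma}2,\frac{\beta\gamma+1}2;\frac d2+\gamma;\frac{r^2}{t^2}\Big).
\]
The function $r^{-\gamma}Y$ is the power series solution of $\partial_t^2z=\partial_r^2z+\frac{d-1+2\gamma}r\partial_rz$ with $z(t,0)=|t|^{-\beta\gamma}$. Hence $Y$ solves the linearized equation
\begin{equation}\label{lin}
\W Y=-(d-1)Y .
\end{equation}

\begin{lem}\label{lim}
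Let $s_n\to0$ be such that $(\lambda(-s_n)/s_n)^{-i\omega}=e^{i\theta}$ for all $n$. Then, along a subsequence,
\[
\phi_n(t,r):=\frac{\phi(s_nt,s_nr)}{\mu(s_n)}\longrightarrow\Re(qe^{i\theta}Y)\qquad\text{in }C^\infty_{\mathrm{loc}}(\mathcal C).
\]
\end{lem}

\begin{proof}
By \eqref{r1} and the equation, a subsequence converges in $C^\infty_{\mathrm{loc}}(\mathcal C)$. Since $\mu(s_n)\to0$, the limit $\phi_\infty$ solves Eq.~\eqref{lin}. We have $\lambda(s_nt)/\lambda(-s_n)\to|t|^\beta$, so Lemma \ref{tail} gives
\[
\frac{Q(s_nr/\lambda(s_nt))-\frac\pi2}{\mu(s_n)}\longrightarrow\Re\big(qe^{i\theta}r^\gamma|t|^{-\beta\gamma}\big).
\]
By \eqref{Qb}, this convergence also holds in $C^\infty_{\mathrm{loc}}(\mathcal C)$. The first bound in \eqref{r1} now shows that $v=\phi_\infty-\Re(qe^{i\theta}Y)$ satisfies
\[ \nm{\partial_t^kv}=O(r^a)\quad\text{for all }k, \]
locally uniformly in $t<0$, with $a=2-\sigma$. We write Eq.~\eqref{lin} as
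\[ r^2\partial_r^2v+(d-1)r\partial_rv+(d-1)v=r^2\partial_t^2v . \]
The propagator of the left-hand side from $r'$ to $r\geq r'$ is $O((r/r')^{-\sigma})$. As $a>-\sigma$, variation of constants from $r=0$ improves $a$ to $a+2$. By iteration, $v$ vanishes to infinite order on the axis, and Lemma \ref{side} gives $v=0$.
\end{proof}

\subsection{Regularity up to the lightcone}
We use the null coordinates $\xi=-t+r$ and $\eta=-t-r$ in the region
\[ \D=\{0<\xi\leq X,\ 0\leq\eta\leq\xi/3\}, \]
where $X>0$ is small. It lies between the lightcone $\eta=0$ and the line $r=|t|/2$, and $r\simeq\xi$ there. Set
\[ w=r^{\frac{d-1}2}\phi,\qquad H(\xi)=\xi^{\frac{d-1}2}\mu(\xi). \]
Then
\begin{equation}\label{null}
4\partial_\xi\partial_\eta w=r^{\frac{d-5}2}G(\phi),\qquad G(\phi)=\tfrac{d-1}2\sin(2\phi)-\tfrac{(d-1)(d-3)}4\phi .
\end{equation}
The quotient $\xi H'/H$ tends to $\kappa:=\frac{d-1}2+(\beta-1)\sigma\geq1$. We fix $X$ so that
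\begin{equation}\label{H}
\Big(\frac\xi{\xi'}\Big)^{\frac12}\leq\frac{H(\xi)}{H(\xi')}\leq\Big(\frac\xi{\xi'}\Big)^{\kappa+1}\qquad\text{for }0<\xi'\leq\xi\leq X.
\end{equation}

\begin{lem}\label{cone}
For every $j\geq0$ we have $\xi^j|\partial_\eta^jw|\lesssim_jH(\xi)$ in $\D$.
\end{lem}

\begin{proof}
Let $j=0$. By \eqref{r1}, $|w|+\xi|\partial_\xi w|\lesssim H(\xi)$ on the line $\eta=\xi/3$. By Eq.~\eqref{null}, $|\partial_\xi\partial_\eta w|\lesssim\xi^{-2}|w|$. Integrating from that line and using \eqref{H}, we obtain for $\eta>0$
\[
|w(\xi,\eta)|\lesssim H(\xi)+\int_{3\eta}^\xi\int_\eta^{\xi'/3}\frac{|w(\xi',\eta')|}{\xi'^2}\,d\eta'\,d\xi'.
\]
Fix a small $\eta_0>0$. Let $M(\vartheta)$ be the supremum of $|w|/H$ over the points of $\D$ with $\eta\geq\eta_0$ and $\eta/\xi\geq\vartheta$. It is finite by compactness. We substitute $\eta'=\vartheta'\xi'$ and use $\int_0^\xi H(\xi')\frac{d\xi'}{\xi'}\leq2H(\xi)$. This yields
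\[ M(\vartheta)\lesssim1+\int_\vartheta^{1/3}M(\vartheta')\,d\vartheta' . \]
By Gronwall's inequality, $M\lesssim1$ uniformly in $\eta_0$, which proves the case $j=0$. In particular, $\phi$ is bounded in $\D$.

By interpolation it remains to treat $j\geq\kappa+2$. Let
\[ N(\xi)=\xi^j\sup_{0\leq\eta\leq\xi/3}|\partial_\eta^jw(\xi,\eta)| . \]
Since $G(0)=0$ and $\phi$ is bounded, Moser's inequality on an interval gives $\|G(\phi)\|_{C^{j-1}}\lesssim\|\phi\|_{C^{j-1}}$, where the norms are taken in the variable $\eta/\xi\in[0,\frac13]$. Hence Eq.~\eqref{null} and interpolation with the case $j=0$ imply
\[ |\partial_\xi\partial_\eta^jw|\leq\xi^{-j-1}\big(\varepsilon N(\xi)+C_\varepsilon H(\xi)\big) \]
for every $\varepsilon>0$. We integrate from $\xi=X$. There $\partial_\eta^jw$ is bounded, because $\psi$ is smooth up to the lightcone. Thus
\[
N(\xi)\leq C\xi^j+\int_\xi^X\Big(\frac\xi{\xi'}\Big)^j\big(\varepsilon N(\xi')+C_\varepsilon H(\xi')\big)\frac{d\xi'}{\xi'} .
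\]
By \eqref{H}, $\xi^j\lesssim H(\xi)$ and $\int_\xi^X(\xi/\xi')^jH(\xi')\frac{d\xi'}{\xi'}\leq H(\xi)$. With $\varepsilon=\frac12$ we conclude that $\sup_{[\xi_0,X]}N/H$ is bounded independently of $\xi_0>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $S$ be the segment $\{\xi=1,\ 0\leq\eta\leq\frac13\}$. By Lemma \ref{cone}, the functions $\phi_n$ of Lemma \ref{lim} are bounded in $C^j(S)$ for every $j$. Hence $\Re(qe^{i\theta}Y)$ is smooth on $S$ up to $\eta=0$.

If $\omega\neq0$, every phase $\theta$ is attained along some sequence $s_n\to0$, because $\lambda(-s)/s$ is continuous and tends to zero. If $\omega=0$, then $q$ and $Y$ are real. In both cases $Y$ itself is smooth on $S$. Since $z=r^2/t^2$ is a smooth coordinate on $S$, the hypergeometric function in the definition of $Y$ is smooth up to $z=1$.

By Frobenius theory, a solution of the hypergeometric equation that is smooth up to $z=1$ is holomorphic there. The equation has no other singular point on the unit circle, so the series has radius of convergence larger than $1$. By the ratio test it must terminate. Thus $\frac{\beta\gamma}2$ or $\frac{\beta\gamma+1}2$ is a nonpositive integer. As $\beta\gamma\neq0$, this is the claim.
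\end{proof}

\section{The main theorems}

We first localize the solutions of Proposition \ref{outer} in the case of Eq.~\eqref{cor}. Let $\lambda$ be admissible on $[0,T]$ with $\lambda(0)>0$. We extend $\lambda$ to $\R$ as required in Proposition \ref{outer}: by zero for $t>T$ if $\lambda(T)=0$, and by positive functions otherwise and for $t<0$. Let $\psi$ and $\psi^n$ be the resulting solutions.

Multiply the data of $\psi$ at $t=0$ by a smooth, compactly supported function of $r$ that equals $1$ for $r\leq2T+2$. By Lemma \ref{wp}, the new data have a smooth evolution in $\{0\leq t\leq T,\ r\geq1+t\}$. It vanishes for large $r$ and agrees with $\psi$ for $r\leq2T+2-t$. We glue it to $\psi$ and obtain a corotational map $U$ on $[0,T]\times\R^d$ that is smooth outside $(\lambda^{-1}(0)\cap[0,T])\times\{0\}$.

The same procedure turns $\psi^n$ into smooth wave maps $U^n$ on $[0,T]\times\R^d$, all constant outside a fixed compact set. They converge to $U$ in $C^\infty_{\mathrm{loc}}$ for $x\neq0$, and their data converge in $C^\infty$. By \eqref{o3},
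\begin{equation}\label{grad}
|\nabla_{t,x}U^n|+|\nabla_{t,x}U|\lesssim\frac1{|x|+\lambda(t)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
The map $U$ is smooth away from $(T,0)$, so it is the unique smooth evolution of its data on $[0,T)$. It has scale $\lambda$, which together with \eqref{grad} gives $\|\nabla U(t,\cdot)\|_{L^\infty}\simeq1/\lambda(t)$. The remaining statements are \eqref{o1} and \eqref{o2}, since $\sigma\geq\frac12$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iff}]
Write $\lambda$ as a function of $s=T-t$. Logarithmico-exponential functions are closed under differentiation, and each has a limit in $[-\infty,\infty]$ as $s\to0$, see \cite{Har}. Let $\beta=\lim s\lambda'(s)/\lambda(s)\in[1,\infty]$. Then $\lambda=O(s^k)$ for all $k$ if and only if $\beta=\infty$.

If $\beta=\infty$, each root $\lambda^{1/N}$ is $O(s^k)$ for all $k$, and by l'H\^opital's rule so are its derivatives. Thus $\lambda$ is admissible near $T$ and Theorem \ref{main} applies.

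Let $\beta<\infty$. If $a$ is logarithmico-exponential and bounded, then the limit of $sa'$ must be zero, for otherwise $a$ would diverge. Starting from $a=s\lambda'/\lambda$, we see inductively that all $(s\partial_s)^ka$ are bounded. Hence \eqref{regvar} holds, and Theorem \ref{rigid} excludes a smooth solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{set}]
Choose a smooth $\theta\geq0$ with zero set $Z$ and let $\lambda=e^{-1/\theta}$. The function $|x|^{-2}$ is locally integrable for $d\geq3$. By \eqref{grad} and dominated convergence, $\nabla_{t,x}U^n\to\nabla_{t,x}U$ in $L^2(\R^d)$ at every time, and also in $L^2([0,T]\times\R^d)$. Thus $U$ is a weak solution and its energy is conserved. It is smooth outside $Z\times\{0\}$. For $t\in Z$, \eqref{o2} shows that $U(t,x)-(x/|x|,0)\to0$ as $x\to0$, so $U$ is discontinuous at $(t,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{other}]
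With $\psi=r^\alpha u$, Eqs.~\eqref{nlw} and \eqref{ym} take the form \eqref{gen} with
\begin{align*}
b&=d-1-2\alpha,& f(\psi)&=\alpha(d-2-\alpha)\psi-\psi^p,\\
b&=d-3,& f(\psi)&=(d-2)\psi(1-\psi)(2-\psi),
\end{align*}
respectively. In both cases $b>1$ is precisely the condition of supercriticality. Assumption (A2) holds with $g=-u^p$ and $g=(d-2)u^2(r^2u-3)$. Assumption (A3) holds with $\psi_\infty^{p-1}=\alpha(d-2-\alpha)$ and $\psi_\infty=1$. We cut off $f$ outside $[-1,\psi_{\max}+1]$, which gives (A1) and preserves (A2) and (A3).

Let $\psi$ be the solution from Proposition \ref{outer} for the modified equation. By \eqref{o1}, there is an $r_0>0$ such that $|\psi-Q(r/\lambda)|<1$ for $T-r_0\leq t<T$ and $r\leq r_0$. There $u=r^{-\alpha}\psi$ solves the original equation, and $u(t,0)=\lambda(t)^{-\alpha}$.

Multiply the data of $u$ at time $t_0$ by a fixed cutoff that equals $1$ for $r\leq r_0/2$ and vanishes for $r\geq r_0$. On $r\geq r_0/8$ these data are bounded in every $C^k$, uniformly as $t_0\to T$. If $T-t_0$ is small, the one-dimensional local theory therefore gives a smooth solution in $\{t_0\leq t\leq T,\ r\geq r_0/8+t-t_0\}$. It agrees with $u$ for $r\leq r_0/2-(t-t_0)$, and gluing the two solutions completes the proof.
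\end{proof}

\end{document}
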